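\documentclass[12pt,a4paper,oneside,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\I}{\mathcal I}
\newcommand{\E}{\mathcal E}
\newcommand{\LL}{\mathbb L}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\tw}{tw}

\begin{document}

\title[Simple closed geodesics in a homology class]{The Growth of Simple Closed Geodesics in a Prescribed Homology Class on Punctured Tori}
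\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hyperbolic surface, simple closed geodesics, mapping class group, Teichm\"uller flow.}

\begin{abstract}
By a theorem of Mirzakhani, the number of simple closed geodesics of length $\le L$ on a hyperbolic surface is asymptotic to a constant times a power of $L$. We show that on a torus with $n\ge2$ punctures no such law holds once the homology class is prescribed, and we find what replaces it. There is an exponent $\delta\in(2n-\frac12,2n)$ such that every homology class of a non-separating curve contains
\[
L^{\delta}\exp\bigl(-\Theta((\log L)^{1/3})\bigr)
\]
simple closed geodesics of length $\le L$. If only the image of the class in the closed torus is prescribed, then the number of geodesics is $L^{\delta}(\log L)^{-3/2}$ up to bounded factors.
\end{abstract}

\maketitle

\section{Introduction}

Given a complete hyperbolic surface $S$ of finite area and a class $x\in H_1(S,\Z)$, denote by $h_S(L,x)$ the number of oriented simple closed geodesics in the class $x$ whose length is at most $L$. For the surface $S_{g,n}$ of genus $g$ with $n$ punctures we write $h_{g,n}(L,x)$. The aim of this paper is to find the growth of this function in genus one.

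Without the word ``simple'', or without the condition on homology, the answer is known. The number of all primitive closed geodesics is asymptotic to $e^L/L$ (see \cite{Bus}). Phillips and Sarnak \cite{PS} proved that on a closed surface of genus $g$, prescribing the homology class changes this to $ce^L/L^{g+1}$. Mirzakhani \cite{Mirz} proved that the number of simple closed geodesics of a given topological type is asymptotic to $cL^{6g-6+2n}$.

The two conditions were first imposed together by Patsankov \cite{Pat}. Following that paper, we call $x$ \emph{strictly primitive} if its image $\bar x$ in the homology of the closed surface is primitive. These are exactly the classes of non-separating simple closed curves. For $g\ge1$ and $g+n\ge3$, Patsankov proved that $h_{g,n}(L,x)\ge cL^{6g-8+2n}$. The main result of \cite{Pat} concerns the first nontrivial surface $S_{1,2}$, for which it gives
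\[
cL^{3.011\ldots}\le h_{1,2}(L,x)\le CL^4 .
\]
The numerical experiments in \cite{Pat} start from the hypothesis $h_{1,2}(L,x)\sim CL^{a}$ and point to a value of $a$ near $3.5$. Our main result is the following.

\begin{theorem}\label{th_main}
Let $n\ge2$. There are a number $\delta\in(2n-\frac12,2n)$ and constants $C_1,C_2>0$, depending only on $n$, with the following property. For every hyperbolic metric on $S_{1,n}$, every strictly primitive class $x$ and all sufficiently large $L$,
\[
L^{\delta}e^{-C_1(\log L)^{1/3}}\le h_{1,n}(L,x)\le L^{\delta}e^{-C_2(\log L)^{1/3}} .
\]
In the upper bound the threshold for $L$ does not depend on $x$.
\end{theorem}

Thus $h_{1,n}(L,x)$ is not comparable to any function $L^a(\log L)^b$. In particular, the analogue of Mirzakhani's formula is false in a homology class. The correction comes from the classes of loops around the punctures. If these are disregarded, we obtain the exact order of growth.

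\begin{theorem}\label{th_closed}
Let $n\ge2$, fix a hyperbolic metric on $S_{1,n}$, and let $v$ be a primitive homology class of the closed torus. There is a constant $C>0$ such that for all sufficiently large $L$,
\[
\frac1C\,\frac{L^{\delta}}{(\log L)^{3/2}}\le\sum_{\bar x=v}h_{1,n}(L,x)\le C\,\frac{L^{\delta}}{(\log L)^{3/2}},
\]
where $\delta$ is the exponent from Theorem \ref{th_main}.
\end{theorem}

For $n=2$ this theorem counts the vertices of length $\le L$ in the cycle complex $\mathcal B_{1,2}$ of \cite{Pat}.

\begin{remark}
The exponent is $\delta=2n-1+\sqrt{1-\lambda_0}$, where $\lambda_0$ is the bottom of the spectrum of the Laplacian along Teichm\"uller discs on the Torelli cover of the space of quadratic differentials. This is an analogue of the Elstrodt--Patterson--Sullivan formula \cite{Sul}. Replacing punctures by geodesic boundary components changes the lengths of simple closed geodesics by bounded factors \cite[Section 2.4]{Pat}, so both theorems hold for such surfaces too.
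\end{remark}

\begin{remark}
We do not compute $\delta$ in closed form, and we do not show that $C_1$ and $C_2$ can be taken arbitrarily close. The method does not cover genus $g\ge2$. It uses the action of $\SL_2(\Z)$ on a tree and the fact that the stabilizer of a vector in this group is abelian.
\end{remark}

Both theorems reduce to counting orbit points of subgroups of the mapping class group in Teichm\"uller space. Asymptotics for such counts are known for the whole group \cite{ABEM} and for subgroups with finite Bowen--Margulis measure \cite{GeMa}. There the growth is purely exponential, so our subgroups lie outside that theory. Our corrections are instead those of random walks. The power $3/2$ occurs in the local limit theorem on hyperbolic groups \cite{GL,Go}. The power $1/3$ occurs on polycyclic groups \cite{Al} and on Varopoulos' class B of Lie groups \cite{Var}.

Here is the idea of the proof. A curve of length $L$ corresponds to a Teichm\"uller geodesic of length $t=\log L$. Along it we follow the \emph{height}, which is the logarithm of the length of a fixed class on the flat torus obtained by filling in the punctures. The height behaves like a diffusion. Keeping it below $M$ for time $t$ costs a factor $e^{-ct/M^2}$. If it exceeds $M$, then by pushing a puncture at different heights we can modify the geodesic in exponentially many ways, and the modification can be read off from the resulting homology class. So a single class receives only a fraction $e^{-cM}$ of such geodesics. The two costs balance at $M=t^{1/3}$. The main difficulty is that excursions into the thin part of moduli space produce long jumps. We control them using the inequality $\delta>2n-\frac12$.

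We write $f\ll g$ if $f\le Cg$, and $f\asymp g$ if $f\ll g\ll f$. The positive constants $C,c$ may change from line to line. They depend only on $n$, the metric and the auxiliary choices fixed along the way.

Section \ref{sec_prel} contains background material. In Section \ref{sec_gen} we pass from curves to mapping classes, define $\delta$ and prove the lower bound in Theorem \ref{th_main}. Theorem \ref{th_closed} is proved in Section \ref{sec_closed}, and the upper bound in Theorem \ref{th_main} in Section \ref{sec_main}.

\section{Preliminaries}\label{sec_prel}

\subsection{Homology and Teichm\"uller space}
From now on $S=S_{1,n}$ with $n\ge2$, $G$ is the pure mapping class group of $S$, and $H=H_1(S,\Z)$. Filling in the punctures gives surjections $H\to\Z^2$, $x\mapsto\bar x$, and $G\to\Gamma=\SL_2(\Z)$, $\gamma\mapsto\bar\gamma$. The kernel $\Pi\cong\Z^{n-1}$ of the first is fixed pointwise by $G$. Let $V$ be the set of primitive vectors in $\Z^2$, and put
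\[
V_r=\{v\in V\mid \log\|v\|\le r\}.
\]
We use the Euclidean norm for vectors and the operator norm for matrices. It is convenient to let $G$ act on the right, by $x\cdot\gamma=\gamma^{-1}x$ and $v\cdot\gamma=\bar\gamma^{-1}v$.

Fix an oriented simple closed curve $\alpha$ whose class $x_0$ has image $v_0=(1,0)$. The orbit $G\alpha$ consists of all oriented non-separating curves. We use three subgroups $\I\subset K\subset G_0$. They are the kernel of the action on $H$, the kernel of $G\to\Gamma$, and the stabilizer of $v_0$. The quotients $K/\I$ and $G_0/K$ are abelian.

Let $\T$ be the Teichm\"uller space of $S$ with the Teichm\"uller metric $d$. Filling in the punctures gives a holomorphic, equivariant, $1$-Lipschitz map $\tau\colon\T\to\mathbb H$ to the upper half-plane of curvature $-4$. Choose $o\in\T$ with $\tau(o)=i$ and put $|\gamma|=d(o,\gamma o)$. Then $\log\|\bar\gamma\|\le|\gamma|$. Kerckhoff's formula gives
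\begin{equation}\label{eq_Ker}
e^{|\gamma|}\asymp\sup_{\beta}\ell(\gamma\beta)/\ell(\beta),
\end{equation}
where $\ell$ is hyperbolic length and $\beta$ runs over essential simple closed curves. In particular, the matrix of $\gamma$ on $H$ has norm $\ll e^{|\gamma|}$.

\begin{definition}
The \emph{height} $\hgt(v,X)$ of $v\in V$ at $X\in\T$ is the logarithm of the length of $v$ on the flat torus $\tau(X)$ of unit area.
\end{definition}

The height is $1$-Lipschitz in $X$. It satisfies $\hgt(v,o)=\log\|v\|$ and $\hgt(v,\gamma X)=\hgt(v\cdot\gamma,X)$.

A function $f\colon G\to[0,\infty)$ defines, on any right $G$-set $Y$, the matrix $f(y,y')=\sum_{y\cdot\gamma=y'}f(\gamma)$. We regard it as an operator on $\ell^2(Y)$. The main example is
\[
P_s(\gamma)=e^{-s|\gamma|},
\]
whose matrix is symmetric. The symbol $\one_A$ denotes both the indicator of $A$ and multiplication by it.

Suppose an abelian group acts freely on $Y$ and commutes with $G$. For invariant subsets $A,B$, the norm $\|\one_Af\one_B\|$ is the same on $Y$ and on the quotient. One inequality follows by taking $\ell^2$-norms along the fibres, and the other by using F\o lner sets. This applies to the map $\I\backslash G\to\Gamma$ and to each map $\Gamma\to V$, $g\mapsto g^{-1}u$, with $u\in V$. We write $\|f\|$ for the common norm of $f$ on these three sets.

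\subsection{Concatenation of geodesics}
Call two segments \emph{$C$-close} if their corresponding endpoints are at distance $\le C$ and their Hausdorff distance is $\le C$.

\begin{theorem}[Rafi {\cite[Theorem C]{Rafi}}]\label{th_Rafi}
For every $r$ there is $C$ such that a Teichm\"uller segment starting in $B(\gamma o,r)$ and ending in $B(\gamma'o,r)$ is $C$-close to $[\gamma o,\gamma'o]$.
\end{theorem}

The next lemma is a version of Yang's extension lemma \cite{Yang}.

\begin{lemma}\label{le_glue}
There are a finite set $F\subset\I$ and a constant $C$ with the following property. For any $\gamma_1,\dots,\gamma_N\in G$ one can choose $f_1,\dots,f_{N-1}\in F$ so that for
\[
\gamma=\gamma_1f_1\gamma_2\cdots f_{N-1}\gamma_N
\]
the segment $[o,\gamma o]$ divides into $N$ consecutive parts, the $i$-th of which is $C$-close to $q_i[o,\gamma_io]$. Here $q_i=\gamma_1f_1\cdots\gamma_{i-1}f_{i-1}$. If $N=2$ and $\gamma_2=1$, then moreover $[o,\gamma\rho o]$ passes within $C$ of $\gamma_1o$ for every $\rho\in G$ fixing $\alpha$.
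\end{lemma}

\begin{proof}
The infinite normal subgroup $\I$ contains a pseudo-Anosov element $\psi$. Consider the translates $Y$ of its axis, with nearest point projections $\pi_Y$, and put $d_Y(X,X')=\operatorname{diam}(\pi_YX\cup\pi_YX')$. These axes are strongly contracting \cite{Min}. Hence (see \cite{BBF,ACT}) the projections are coarsely Lipschitz, and there is $B$ such that for $Y\ne Y'$ and $X,X'\in\T$:
\begin{enumerate}
\item[(a)] $\operatorname{diam}\pi_Y(Y')\le B$;
\item[(b)] if $d_Y(X,X')\ge B$, then $[X,X']$ passes within $B$ of $\pi_Y(X)$;
\item[(c)] $d_Y(X,Y')\le B$ or $d_{Y'}(X,Y)\le B$.
\end{enumerate}
Take conjugates $\psi_1,\dots,\psi_4$ of $\psi$ with distinct axes $A_1,\dots,A_4$. By (c) there is $B'$ such that every point $X$ satisfies $d_{A_j}(o,X)\le B'$ for all but at most one $j$. Let $F=\{\psi_j^m\}$ with $m$ large. Below, ``near'' means at a distance bounded independently of $m$ and $N$.

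Choose $f_i=\psi_j^m$ successively so that
\[
d_{A_j}(o,\gamma_i^{-1}o)\le B',\qquad d_{A_j}(o,\gamma_{i+1}o)\le B',\qquad Y_i:=q_i\gamma_iA_j\ne Y_{i-1}.
\]
At most three values of $j$ are excluded. Put $X_i=q_i\gamma_io$ and $X_i'=q_{i+1}o$. For $i<N$ these points are near $Y_i$ and far from each other. By the choice of $f_i$ and by (a), the projections of $q_io$ and $Y_{i-1}$ to $Y_i$ are near $X_i$, and those of $X_{i+1}$ and $Y_{i+1}$ are near $X_i'$.

If $\pi_{Y_{i-1}}(o)$ is near $X_{i-1}$, then $d_{Y_{i-1}}(o,Y_i)>B$, and (c) gives $d_{Y_i}(o,Y_{i-1})\le B$. By induction, $\pi_{Y_i}(o)$ is near $X_i$ for all $i$. By (b), a segment from $o$ to a point near $X_{i+1}$ passes within $B$ of $\pi_{Y_i}(o)$. Starting from $X_N=\gamma o$ and moving backwards, we obtain the division points. Theorem \ref{th_Rafi} gives the closeness of the parts.

Finally, let $\rho$ fix $\alpha$. Extremal length is quasi-convex along Teichm\"uller geodesics \cite{LR}, so the extremal length of $\alpha$ is uniformly bounded on $[o,\rho o]$. It is a proper function on $A_j$. By (b), $d_{A_j}(o,\rho o)$ is therefore bounded. Thus $\gamma\rho o$ projects to $Y_1$ near $X_1'$, and the last assertion follows from (b).
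\end{proof}

We write $\gamma=\gamma_1\#\cdots\#\gamma_N$ and call $\gamma$ the \emph{concatenation}. It acts on $H$ as $\gamma_1\cdots\gamma_N$ does, and $|\gamma|=\sum|\gamma_i|+O(N)$. Since $G$ acts properly, we also have the following principle:
\begin{equation}\label{eq_decode}
\parbox{0.84\textwidth}{\emph{if $\gamma$ is given and the division points are known up to a bounded error, then there are at most $C^N$ possibilities for $(\gamma_1,\dots,\gamma_N)$.}}
\end{equation}

\subsection{The thin part}
We use the following form of a theorem of Eskin, Mirzakhani and Rafi.

\begin{theorem}[{\cite[Theorem 1.7]{EMR}}]\label{th_EMR}
There is $R>1$ with the following property. Consider those $\gamma\in G$ for which some Teichm\"uller segment of length $\le t$ joins $B(o,R)$ to $B(\gamma o,R)$ and spends at least $99\%$ of its length at distance $>R-1$ from $Go$. Their number is $\ll e^{(2n-0.98)t}$.
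\end{theorem}

To obtain this form, take $j=1$, $\theta=0.99$ and error $0.01$ in the exponent in \cite{EMR}. Choose $R$ so that the corresponding thick part lies within $R-1$ of $Go$. Then cover $B(o,R)$ by finitely many small balls and sum over the finitely many strata.

\begin{construction}\label{con_sites}
Parametrize $[o,\gamma o]$ by arc length as $X_u$, $0\le u\le|\gamma|$. The \emph{sites} of $\gamma$ are the two end times and the integers $u$ with $d(X_u,Go)\le R$. List them as $0=u_0\le\dots\le u_m=|\gamma|$ with $m\ge1$. Choose $p_i\in G$ with $d(p_io,X_{u_i})\le R$, where $p_0=1$ and $p_m=\gamma$. The elements $p_{i-1}^{-1}p_i$ are the \emph{steps} of $\gamma$. Let $\E$ be the set of all steps of all elements of $G$. Call $\gamma$ \emph{sparse} if it has fewer than $|\gamma|/200$ sites.
\end{construction}

Cutting at $N$ sites gives a factorization
\begin{equation}\label{eq_cut}
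\gamma=\gamma_0\gamma_1\cdots\gamma_N,\qquad \sum|\gamma_i|\le|\gamma|+2RN,
\end{equation}
whose partial products are the corresponding $p_i$. A given factorization comes from at most $C^N$ choices of sites.

If two consecutive sites are more than $1$ apart, then the segment between them stays at distance $>R-1$ from $Go$. Also, every time $u$ with $d(X_u,Go)\le R-1$ is within $1$ of a site. Hence Theorem \ref{th_EMR} gives
\begin{equation}\label{eq_thin0}
\#\{\gamma\mid |\gamma|\le t,\ \gamma\in\E\text{ or $\gamma$ is sparse}\}\ll e^{(2n-0.98)t}.
\end{equation}

\subsection{The Masur--Veech measure}
Let $\mathcal Q$ be the bundle of unit area quadratic differentials over $\T$, with the Teichm\"uller flow $\mathbf g_t$. Nonzero quadratic differentials correspond homeomorphically to filling pairs $(\xi,\zeta)$ of measured foliations \cite{GM}. The flow is $(\xi,\zeta)\mapsto(e^{-t}\xi,e^t\zeta)$. Write $\|\xi\|_X$ for the square root of extremal length. At the base point $X$ of $(\xi,\zeta)$, both $\|\xi\|_X^2$ and $\|\zeta\|_X^2$ equal the area.

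The Masur--Veech measure $\mu$ of a subset of $\mathcal Q$ is the product Thurston measure of the cone of differentials of area $\le1$ over it \cite[Section 2]{ABEM}. The Thurston measure is $G$-invariant and homogeneous of degree $2n$. Let $m^r_t(\gamma)$ be the measure of the set of $q\in\mathcal Q$ such that $q$ lies over $B(o,r)$ and $\mathbf g_tq$ lies over $B(\gamma o,r)$. It vanishes unless $|t-|\gamma||\le2r$. The following is a form of Sullivan's shadow lemma.

\begin{lemma}\label{le_shadow}
For every $r$ we have $m^r_t(\gamma)\le C_re^{-2nt}$. If $r$ is large enough, then $m_t^r(\gamma)\gg e^{-2nt}$ whenever $|\gamma|\le t\le|\gamma|+1$.
\end{lemma}

\begin{proof}
On the cone in question $\|\xi\|_o\le e^r$ and $\|\zeta\|_{\gamma o}\le e^{r-t}$. This gives the upper bound.

Identify projective measured foliations with the sphere $\|\xi\|_o=1$, equipped with the cone measure. Take three minimal uniquely ergodic foliations with disjoint open neighbourhoods $W_1,W_2,W_3$. Filling is an open condition, so they have compact neighbourhoods $U_j$ such that each point of $U_j$ forms a filling pair with each point outside $W_j$. By compactness, all the corresponding lines pass within a bounded distance of $o$.

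Choose $i,j\in\{1,2,3\}$, then $\xi\in U_i$ and $\zeta\in U_j$, independently at random. With probability at least $1/3$ we have $\gamma\zeta\notin W_i$ and $\gamma^{-1}\xi\notin W_j$. In that case the line $(\xi,\gamma\zeta)$ passes near both $o$ and $\gamma o$. If it passes near $\gamma o$ first, then $\|\xi\|_{\gamma o}\ll e^{-|\gamma|}$, which has probability $\ll e^{-2n|\gamma|}$. So for large $|\gamma|$, with probability at least $1/4$, it passes first near $o$ and then near $\gamma o$.

For these $\xi,\zeta$ and a small constant $c$, consider the pairs $(a\xi,a'e^{-|\gamma|}\gamma\zeta)$ with $a,a'\in[c,2c]$. They have area $\le1$, are based near $o$, and arrive near $\gamma o$ at time $|\gamma|$. Their measure is $\gg e^{-2n|\gamma|}$. The finitely many remaining $\gamma$ are handled by increasing $r$.
\end{proof}

We fix such an $r$ and write $m_t=m^r_t$.

\subsection{The Farey tree}
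The vertices of the Farey tessellation are the pairs $\pm v$ with $v\in V$. The group $\Gamma$ acts transitively on the vertices of the dual trivalent tree. Let $*$ be the vertex of the tree given by the triangle $(1,0),(0,1),(1,1)$. The triangles with vertex $\pm v$ form a \emph{line} $\LL_v$ in the tree. The stabilizer of $v$ in $\Gamma$ acts simply transitively on the vertices of $\LL_v$. Each edge lies in two lines, and any two adjacent edges lie in exactly one line.

Let $\tw(v,g)$ be the number of edges common to $\LL_v$ and $[*,g*]$. It equals the distance between the projections of $*$ and $g*$ to $\LL_v$. Hence
\begin{equation}\label{eq_tw}
\tw(v,gg')\le\tw(v,g)+\tw(g^{-1}v,g').
\end{equation}
Fix an end $\omega$ of $\LL_{v_0}$. For $g\in\Gamma$, let $\mathcal L(g)$ be the set of lines having at least two edges in common with the ray $[g*,\omega)$. The \emph{denominator} of $\LL_u$ is $|\det(u,v_0)|$.

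\begin{lemma}\label{le_Farey}
Let $g,g'\in\Gamma$ and $u,v\in V$.
\begin{enumerate}
\item The segment $[*,g*]$ has $\ll\|g\|$ vertices. If it meets $\LL_v$, then $\|v\|\ll\|g\|$ and $\|g^{-1}v\|\ll\|g\|$.
\item $\|g\|\ll\|v\|\,\|g^{-1}v\|\,(1+\tw(v,g))$.
\item If $\LL_u\in\mathcal L(g)$, then $\|g^{-1}u\|\ll\|g^{-1}v_0\|$, and the denominator of $\LL_u$ is $\ll\|g^{-1}v_0\|^2$. For $\ell\ge1$, the number of lines in $\mathcal L(g)$ with denominator $\le e^\ell$ is $\ll\ell$.
\item Some line in $\mathcal L(g)\cap\mathcal L(g')$ meets $[g*,g'*]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Along a path leading away from $*$, each new Farey vertex is the sum of two vertices of the preceding triangle lying in one quadrant. So the $\ell^1$-norm of the newest vertex increases at each step. This gives (1), the last inequality following by symmetry. It also shows that the projection of $*$ to $\LL_v$ is $g_1*$ with $\|g_1\|\ll\|v\|$. Factoring $g$ through the projections of $*$ and $g*$ to $\LL_v$ gives (2).

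Every line in $\mathcal L(g)$ meets the segment from $g*$ to $\LL_{v_0}$. Translating by $g^{-1}$ and applying (1), we get $\|g^{-1}u\|\ll\|g^{-1}v_0\|$. The bound for the denominator follows. The lines in $\mathcal L(g)$ other than $\LL_{v_0}$ correspond to the maximal runs of left or right turns of the ray, that is, to successive convergents of a continued fraction. Their denominators grow at least as fast as the Fibonacci numbers. This proves (3).

The rays from $g*$ and $g'*$ to $\omega$ merge at a vertex of $[g*,g'*]$. The line containing the next two edges satisfies (4).
\end{proof}

\section{General results}\label{sec_gen}

\subsection{From curves to mapping classes}
For a subgroup $\Lambda\subset G$ put $\mathcal N_\Lambda(t)=\#\{\gamma\in\Lambda\mid|\gamma|\le t\}$.

\begin{lemma}\label{le_curves}
There is a constant $C$ such that the following holds.
\begin{enumerate}
\item Every curve $\beta\in G\alpha$ of length $\le L$ equals $\gamma\alpha$ for some $\gamma$ with $|\gamma|\le\log L+C$.
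\item If $\Lambda\supset\I$ and $t\le\log L-C$, then the number of curves in $\Lambda\alpha$ of length $\le L$ is $\gg\mathcal N_\Lambda(t)-\mathcal N_\Lambda(t-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take a spine of $S$ of bounded length, transverse to the geodesic $\beta$. Its union with $\beta$ is a graph of length $\ll L$ whose complementary regions are discs and once-punctured discs. Since $\beta$ does not separate, each unpunctured region meets another region along an edge not contained in $\beta$. Delete such an edge, repeat while possible, and then prune the leaves. The result is a spine $\Theta\supset\beta$ of length $\ll L$.

There are finitely many $G$-orbits of spines with a marked oriented non-separating cycle. Hence $(\Theta,\beta)=\gamma(\Theta',\alpha)$ with $\Theta'$ in a fixed finite list. A simple closed curve $\beta'$ is homotopic to a path of $\ll\ell(\beta')$ edges of $\Theta'$. So $\ell(\gamma\beta')\ll L\,\ell(\beta')$, and \eqref{eq_Ker} gives the claim.

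(2) To $\gamma\in\Lambda$ with $t-1<|\gamma|\le t$ assign the curve $\beta=(\gamma\#1)\alpha\in\Lambda\alpha$. Its length is $\ll e^t$ by \eqref{eq_Ker}. Given $\beta$, fix any $\gamma'$ with $\gamma'\alpha=\beta$. By Lemma \ref{le_glue}, the point $\gamma o$ lies near $[o,\gamma'o]$. Since $|\gamma|$ is known up to $1$, there are boundedly many possibilities for $\gamma$.
\end{proof}

A change of metric, or the action of a fixed mapping class, changes lengths by a bounded factor. So in Theorem \ref{th_closed} we may take $v=v_0$, and in the lower bound of Theorem \ref{th_main} we may take $x=x_0$.

\subsection{The exponent $\delta$}
Let $\Lambda$ be one of $\I,K,G_0$. The group $\SL_2(\R)$ acts unitarily on $L^2(\Lambda\backslash\mathcal Q,\mu)$. On $\mathrm{SO}(2)$-invariant functions its Casimir operator is the nonnegative Laplacian $\Delta$ along Teichm\"uller discs, which have curvature $-4$. This is a self-adjoint operator with quadratic form $\|\nabla f\|^2$, the gradient being taken along the discs. Let $\lambda_0$ be the bottom of its spectrum. The F\o lner argument of Section \ref{sec_prel}, applied to the positivity preserving operator $(\Delta+1)^{-1}$, shows that $\lambda_0$ is the same for the three groups.

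Let $A_t$ be the operator of averaging over circles of radius $t$ in the discs. We recall standard facts from harmonic analysis on the hyperbolic plane. First, $A_t=\Phi_t(\Delta)$, where the spherical function $\Phi_t$ is positive on $[0,1]$ and
\begin{equation}\label{eq_sph}
\Phi_t(1-z^2)\asymp e^{(z-1)t},\qquad |\Phi_t(\lambda)|\le\Phi_t(1-z^2)\quad\text{for }\lambda\ge1-z^2,
\end{equation}
uniformly for $z$ in compact subsets of $(0,1]$. Second, if $z>0$ and $1-z^2<\lambda_0$, then
\begin{equation}\label{eq_Green}
(\Delta-1+z^2)^{-1}=\int_0^\infty\rho_z(t)A_t\,dt .
\end{equation}
Here $\rho_z\ge0$, and $\rho_z(t)\asymp e^{(1-z)t}$ for $t\ge\frac12$, uniformly in $z\in[\frac12,2]$.

\begin{proposition}\label{pr_lambda}
We have $0<\lambda_0\le2/3$.
\end{proposition}

\begin{proof}
Take $\Lambda=K$, and let $|d\tau|$ be the norm of the derivative of $\tau$ along a Teichm\"uller disc. By Kontsevich's formula (see \cite{EKZ}), the mean of $|d\tau|^2$ over $G\backslash\mathcal Q$ is the Lyapunov exponent $L^+$ of the principal stratum $\mathcal Q(1^n,-1^n)$. Chen, M\"oller and Sauvaget \cite[Corollary 1.8]{CMS} proved that
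\[
L^+=\frac{2}{1+\frac{(2n-2)!!}{(2n-3)!!}} .
\]
In particular, $0<L^+\le2/3$.

Let $\psi$ be a smooth compactly supported function on $\mathbb H$. For $g\in\SL_2(\R)$ put $f_g=\psi(g\tau(\cdot))$. Since $\tau$ is holomorphic, $|\nabla f_g|=|d\tau|\,|\nabla\psi|(g\tau)$. Integrating over a fundamental domain for $\SL_2(\R)/\Gamma$ and unfolding, we obtain
\[
\lambda_0\le\frac{\int\|\nabla f_g\|^2\,dg}{\int\|f_g\|^2\,dg}=L^+\,\frac{\|\nabla\psi\|^2}{\|\psi\|^2}.
\]
The infimum of the last quotient is $1$, so $\lambda_0\le2/3$.

The function $b=-\frac12\log\operatorname{Im}\tau$ satisfies $|\nabla b|=|d\tau|$ and $\Delta b=-2|d\tau|^2$. Integrating $f^2\Delta b$ by parts and applying the Cauchy--Schwarz inequality gives $\int|d\tau|^2f^2\le\|\nabla f\|^2$. Suppose that $\|f_j\|=1$ and $\|\nabla f_j\|\to0$. Let $\bar f_j$ be the function on the stratum obtained by taking $\ell^2$-norms along the fibres. Then $\|\nabla\bar f_j\|\to0$. The Laplacian of the stratum has a spectral gap \cite{AR,AG}, so $\bar f_j$ tends to a positive constant in $L^2$. But $\int|d\tau|^2\bar f_j^{\,2}\to0$, which contradicts $L^+>0$.
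\end{proof}

We now define
\[
z_0=\sqrt{1-\lambda_0},\qquad \delta=2n-1+z_0 .
\]
Then $0.577<z_0<1$. In particular $\delta\in(2n-\frac12,2n)$, and \eqref{eq_thin0} gives
\begin{equation}\label{eq_thin}
\sum_{\gamma\in\E\text{ or $\gamma$ sparse}}e^{-(\delta-0.55)|\gamma|}<\infty .
\end{equation}
In the rest of the paper $s=\delta+\eps$ with $0<\eps\le1$, unless stated otherwise. All constants are independent of $\eps$.

\begin{proposition}\label{pr_DG}
Let $\Lambda$ be one of $\I,K,G_0$.
\begin{enumerate}
\item For $A,B\subset\Lambda\backslash G$, let $d(A,B)$ be the least $|\gamma|$ such that $A\gamma$ meets $B$. Then
\[
\|\one_AP_s\one_B\|\ll\eps^{-1}e^{-\frac12\sqrt\eps\,d(A,B)} .
\]
\item The series $\sum_{\gamma\in\Lambda}e^{-s'|\gamma|}$ converges for $s'>\delta$ and diverges for $s'<\delta$.
\item The series $\sum_{\gamma\in K}e^{-\delta|\gamma|}$ converges.
\end{enumerate}
\end{proposition}

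\begin{proof}
(1) Let $\chi$ be the indicator of the part of $\mathcal Q$ lying over $B(o,r)$. Define a bounded operator $\mathcal J\colon\ell^2(\Lambda\backslash G)\to L^2(\Lambda\backslash\mathcal Q)$ by
\[
\mathcal Ja(q)=\sum_{\gamma\in G}a(\Lambda\gamma)\chi(\gamma^{-1}q).
\]
Unfolding gives $\mathcal J^*A_t\mathcal J=m_t$. Let $z=z_0+\eps$, and let $a,b\ge0$ be supported on $A$ and $B$. By Lemma \ref{le_shadow} and \eqref{eq_Green},
\[
\langle a,P_sb\rangle\ll\langle\mathcal Ja,u\rangle,\qquad\text{where }u=(\Delta-1+z^2)^{-1}\mathcal Jb .
\]
We now use the Davies--Gaffney argument. Let $\phi$ be the distance in $\Lambda\backslash\T$ to the support of $\mathcal Jb$, truncated at $\max(d(A,B)-2r,0)$. Put $w=e^{\sqrt\eps\phi/2}$. Then
\[
\langle\mathcal Jb,w^2u\rangle=\|\nabla(wu)\|^2-\|u\nabla w\|^2-(1-z^2)\|wu\|^2\ge\Bigl(z^2-z_0^2-\frac\eps4\Bigr)\|wu\|^2 .
\]
Here $z^2-z_0^2\ge\eps$, and $w=1$ on the support of $\mathcal Jb$. Hence $\|wu\|\ll\eps^{-1}\|b\|$. On the support of $\mathcal Ja$ we have $w\gg e^{\sqrt\eps d(A,B)/2}$, and (1) follows.

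(2) The series is a diagonal entry of $P_{s'}$, so it converges for $s'>\delta$. Suppose it converges for $s'=2n-1+z$ with $0<z<z_0$. Let $f$ be bounded, $\mathrm{SO}(2)$-invariant and compactly supported. For some $r'$, Lemma \ref{le_shadow} gives
\[
|\langle A_tf,f\rangle|\le C_f\sum_{\gamma\in\Lambda}m^{r'}_t(\gamma)\le C_f'e^{(z-1)t}.
\]
By \eqref{eq_sph}, the spectral measure of $f$ vanishes on $[0,1-z^2)$. Such functions are dense, so $\lambda_0\ge1-z^2$, a contradiction.

(3) Coulon \cite[Theorem 1.3]{Cou} proved the following for proper actions with a strongly contracting element. If the Poincar\'e series of a normal subgroup diverges at its critical exponent, then this exponent equals that of the whole group. By Mirzakhani's theorem and Lemma \ref{le_curves}(1), the exponent of $G$ is at least $2n$, which is greater than $\delta$.
\end{proof}

In particular $\|P_s\|\ll1/\eps$. Let $P_s^{\le T}$ and $P_s^{>T}$ be the restrictions of the function $P_s$ to $|\gamma|\le T$ and $|\gamma|>T$. For $T\ge1$ we have $P_\delta^{\le T}\le eP_{\delta+1/T}$, and therefore
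\begin{equation}\label{eq_trunc}
\|P_\delta^{\le T}\|\ll T,\qquad P_s^{>T}\le e^{-\eps T/2}P_{\delta+\eps/2}.
\end{equation}

\subsection{Cutting and localization}

\begin{lemma}\label{le_cut}
Let $\delta\le s\le\delta+1$, $\Omega\subset V$, and $\|\one_\Omega P_s\one_\Omega\|\le Z$ with $Z\ge1$. Let $W_t(v,w)$ be the sum of $e^{-s|\gamma|}$ over all non-sparse $\gamma$ such that $|\gamma|\ge t$, $v\cdot\gamma=w$, and $v\cdot p_i\in\Omega$ for all the elements $p_i$ of Construction \ref{con_sites}. Then $\|W_t\|\ll Ze^{-ct/Z}$.
\end{lemma}

\begin{proof}
Let $1\le N\le t/200$. Each such $\gamma$ can be cut at $N$ sites in at least $(t/(200N))^N$ ways. By \eqref{eq_cut}, we have the entrywise inequality
\[
\Bigl(\frac{t}{200N}\Bigr)^NW_t\le C^N(\one_\Omega P_s\one_\Omega)^{N+1}.
\]
Take $N=\lfloor t/(200eCZ)\rfloor$. If this number is zero, use $\|W_t\|\le Z$.
\end{proof}

\begin{corollary}\label{cor_norm}
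We have $\|P_s\|\asymp1/\eps$.
\end{corollary}

\begin{proof}
Apply the lemma with $\Omega=V$ and $Z=\|P_s\|$. Together with \eqref{eq_thin}, it shows that $P_{s'}$ is bounded for $s'>\max(s-c/Z,\delta-0.55)$. Proposition \ref{pr_DG}(2) then forces $s-c/Z\ge\delta$, that is, $Z\ge c/\eps$.
\end{proof}

\begin{lemma}\label{le_loc}
Let $M=\eps^{-1/2}$. There is a set $\Omega\subset\I\backslash G$ with at most $e^{CM}$ elements such that $\|\one_\Omega P_s\one_\Omega\|\gg1/\eps$ and $\log\|\bar y\|\le CM$ for all $y\in\Omega$.
\end{lemma}

\begin{proof}
We first describe one reduction step. Suppose that $\|\one_\Omega P_s\one_\Omega\|\ge a/\eps$. We claim that there is $B=B(a)$ with the following property. Let $\phi\colon\Omega\to\R$ satisfy $|\phi(y)-\phi(y')|\le1$ whenever $d(y,y')\le BM$. Then one of the sets $\Omega'=\{j\le\phi<j+2\}$, $j\in\Z$, satisfies $\|\one_{\Omega'}P_s\one_{\Omega'}\|\ge a/(5\eps)$.

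Put $\Omega_j=\{j\le\phi<j+1\}$. Select each integer independently with probability $1/2$. Let $A$ be the union of the $\Omega_i$ with $i$ selected. Let $A'$ be the union of the $\Omega_j$ such that none of $j-1,j,j+1$ is selected. Then $d(A,A')>BM$, and
\[
\sum_{|i-j|\ge2}\one_{\Omega_i}P_s\one_{\Omega_j}=16\,\mathbb E\,[\one_AP_s\one_{A'}].
\]
By Proposition \ref{pr_DG}(1), this operator has norm $\le a/(2\eps)$ if $B$ is large. The rest of $\one_\Omega P_s\one_\Omega$ is dominated by the sum of two block diagonal matrices, with blocks $\Omega_j\cup\Omega_{j+1}$ for even and for odd $j$. The claim follows.

Start with $\Omega=\I\backslash G$, using Corollary \ref{cor_norm}. Apply the step to $\phi(y)=(\log\operatorname{Im}\tau(yo))/(CM)$. On the resulting set, $\operatorname{Im}\tau(yo)$ lies in an interval $[Y,Ye^{CM}]$. Next apply it to $\phi(y)=\operatorname{Re}\tau(yo)/(Ye^{C'M})$. The points $\tau(yo)$ now form a set of diameter $\ll M$. Left translations preserve the matrix $P_s$, so we may assume that $\log\|\bar y\|\ll M$ on $\Omega$.

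Fix a splitting $H=\Z^2\oplus\Pi$. An element $y$ acts by $(v,p)\mapsto(\bar yv,\,p+b_yv)$. It is determined by $\bar y$ and the integer matrix $c_y=b_y\bar y^{-1}$. We have
\[
c_{y\gamma}-c_y=b_\gamma\bar\gamma^{-1}\bar y^{-1},
\]
and this has norm $\le e^{CM}$ for $y\in\Omega$ and $|\gamma|\le BM$. Apply the step to each of the $2(n-1)$ entries of $c_y$, divided by $e^{CM}$. At most $e^{C''M}$ elements remain.
\end{proof}

\subsection{Lower bound}

\begin{theorem}\label{th_lower}
For large $t$ we have $\mathcal N_\I(t)\ge\exp(\delta t-Ct^{1/3})$.
\end{theorem}

\begin{proof}
Take $\eps=t^{-2/3}$, and let $\Omega$ be as in Lemma \ref{le_loc}. By \eqref{eq_trunc}, discarding the terms with $|\gamma|\le c/\eps$ or $|\gamma|>C/\eps$ reduces $\|\one_\Omega P_s\one_\Omega\|$ by at most a half. So there is $T\asymp1/\eps$ such that the indicator $f$ of $\{T<|\gamma|\le T+1\}$ satisfies $\|\one_\Omega f\one_\Omega\|\ge ce^{\delta T}$. This matrix is symmetric, so for even $N$,
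\[
(ce^{\delta T})^N\le\operatorname{tr}(\one_\Omega f\one_\Omega)^N\le|\Omega|\cdot\#\{(\gamma_1,\dots,\gamma_N)\mid f(\gamma_i)=1,\ \gamma_1\cdots\gamma_N\in\I\}.
\]
The concatenation of such a tuple lies in $\I$ and has length at most $t_1=N(T+C)$. Each division point is determined by the previous one up to a bounded error. By \eqref{eq_decode}, concatenation is at most $C^N$-to-one on these tuples.

Choose the largest even $N$ with $t_1\le t$. Then $N\ll t^{1/3}$, $t-t_1\ll t^{2/3}$, and
\[
\mathcal N_\I(t_1)\ge\exp(\delta t_1-Ct^{1/3}).
\]
Repeat the argument with $t-t_1$ in place of $t$, and then once more. This gives $t_1,t_2,t_3\ge0$, each satisfying the last inequality, with $0\le t-t_1-t_2-t_3\ll t^{8/27}$. Concatenation of triples is $O(t^2)$-to-one. Therefore $\mathcal N_\I(t+C)\ge\exp(\delta t-C't^{1/3})$.
\end{proof}

All curves in $\I\alpha$ represent $x_0$. So Theorem \ref{th_lower} and Lemma \ref{le_curves}(2) prove the lower bound in Theorem \ref{th_main}.

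\section{Case of a class in the closed torus}\label{sec_closed}

\subsection{Mean square estimate}
For $g\in\Gamma$ put $\bar P_s(g)=\sum_{\bar\gamma=g}e^{-s|\gamma|}$. Define
\[
\eta_s=\sum_{g\in\Gamma}\bar P_s(g)^2,\qquad\theta(r)=\min(r,\eta_s)^{1/2}\quad(r\ge1).
\]
Then $\theta\ge1$, and $\theta(ar)\le\sqrt a\,\theta(r)$ for $a\ge1$. The next lemma adapts an argument used for Green functions of random walks in \cite{GL,Go}.

\begin{lemma}\label{le_square}
We have $\eta_s\ll\eps^{-1/2}$, and $\sum_{\log\|g\|\le r}\bar P_s(g)^2\ll\theta(r)^2$ for $r\ge1$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq_super}
\bar P_s(g_1g_2)\gg\bar P_s(g_1)\bar P_s(g_2).
\end{equation}
For $\gamma$ with $\bar\gamma=g_1g_2$, let $\nu(\gamma)$ be the number of $p\in G$ such that $\bar p=g_1$ and $po$ lies within $C$ of $[o,\gamma o]$. Here $C$ is the constant from Lemma \ref{le_glue}. Concatenation gives
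\[
\sum_\gamma\nu(\gamma)e^{-s|\gamma|}\gg\bar P_s(g_1)\bar P_s(g_2).
\]
Two such elements $p,p'$, taken in a suitable order, satisfy $|p|+|p^{-1}p'|+|p'^{-1}\gamma|\le|\gamma|+4C$. Hence
\[
\sum_\gamma\nu(\gamma)^2e^{-s|\gamma|}\ll\bar P_s(g_1)\bar P_s(1)\bar P_s(g_2).
\]
By Proposition \ref{pr_DG}(3), $\bar P_s(1)\ll1$. The Cauchy--Schwarz inequality now gives \eqref{eq_super}.

Let $u_k$ be the sum of $\bar P_s(g)^2$ over the shell $k\le\log\|g\|<k+1$. Let $\iota\in\Gamma$ be the rotation by $\pi/2$. For $g_1,g_2$ in this shell, one of the products $g=g_1g_2$ and $g=g_1\iota g_2$ has norm at least $\|g_1\|\|g_2\|/\sqrt2$. The point $g_1i\in\mathbb H$ is then near the midpoint of $[i,gi]$, so each $g$ arises boundedly often. By \eqref{eq_super},
\[
u_k^2\ll u_{2k-1}+u_{2k}+u_{2k+1}.
\]
The number $U=\sup_ku_ke^{k\sqrt\eps}$ is finite by Proposition \ref{pr_DG}(1), and we have shown that $U^2\ll U$. Thus $u_k\ll e^{-k\sqrt\eps}$, which implies both assertions.
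\end{proof}

\subsection{Estimates on the set of primitive vectors}
We now turn Lemma \ref{le_square} into bounds for operators on $\ell^2(V)$. Both proofs depend on the fact that the number $0.55$ in \eqref{eq_thin} exceeds $1/2$.

For $\sigma\in G$ let $\Omega_\sigma$ be the set of $u\in V$ such that $\LL_u$ meets $[*,\bar\sigma*]$. By Lemma \ref{le_Farey}(1),
\begin{equation}\label{eq_Omega}
|\Omega_\sigma|\ll e^{|\sigma|},\qquad \Omega_\sigma\subset V_{r_\sigma},\qquad\Omega_\sigma\cdot\sigma=\Omega_{\sigma^{-1}}\subset V_{r_\sigma},
\end{equation}
where $r_\sigma=|\sigma|+C\ge1$.

\begin{proposition}\label{pr_vector}
For $r,\ell\ge1$ and $v\in V_\ell$ we have $\|\one_{V_r}P_s\one_v\|\ll\theta(r)\sqrt\ell$.
\end{proposition}

\begin{proof}
Let $A$ be the best constant in this inequality for the given $s$. Then $1\le A<\infty$. Fix $J\ge1$, and split the sum
\[
P_s(v,w)=\sum_{g^{-1}v=w}\bar P_s(g)
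\]
according to whether $\tw(v,g)\le J$ or $\tw(v,g)>J$.

For each $w\in V_r$ the first part has at most $2J+1$ terms. By Lemma \ref{le_Farey}(2), they satisfy $\log\|g\|\le r+\ell+\log J+C$. By the Cauchy--Schwarz inequality and Lemma \ref{le_square}, the norm of this part in $\ell^2(V_r)$ is
\[
\ll\sqrt J\,\theta(r+\ell+\log J)\ll J^{0.51}\theta(r)\sqrt\ell .
\]

Put $\beta=0.52$. The second part is at most $J^{-\beta}\sum_{v\cdot\gamma=w}\tw(v,\bar\gamma)^\beta e^{-s|\gamma|}$. By \eqref{eq_tw}, the number $\tw(v,\bar\gamma)^\beta$ is at most the sum of $\tw(v\cdot p_{i-1},\bar\sigma_i)^\beta$ over the steps $\sigma_i$ of $\gamma$. Cutting at both ends of a step, we bound the second part by
\[
CJ^{-\beta}\sum_{\sigma\in\E}e^{-\delta|\sigma|}\sum_{u\in\Omega_\sigma}P_s(v,u)\,\tw(u,\bar\sigma)^\beta\,P_s(u\cdot\sigma,w).
\]
Each edge lies in two lines, so $\sum_u\tw(u,\bar\sigma)\ll e^{|\sigma|}$. Since $2\beta\ge1$, the function $u\mapsto\tw(u,\bar\sigma)^\beta$ has $\ell^2$-norm $\ll e^{\beta|\sigma|}$. By \eqref{eq_Omega}, the norm of the inner sum in $\ell^2(V_r)$ is therefore
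\[
\ll A\theta(r_\sigma)\sqrt\ell\cdot e^{\beta|\sigma|}\cdot A\theta(r)\sqrt{r_\sigma}.
\]
The sum over $\sigma$ converges by \eqref{eq_thin}. Altogether,
\[
A\le C\bigl(J^{0.51}+J^{-0.52}A^2\bigr).
\]
Choosing $J^{0.52}=2CA$ gives $A\ll A^{51/52}$. Hence $A\ll1$.
\end{proof}

The next proof follows the pattern of Haagerup's inequality for free groups \cite{Ha}.

\begin{proposition}\label{pr_operator}
For $r,\ell\ge1$ we have $\|\one_{V_r}P_s\one_{V_\ell}\|\ll\theta(r)\ell^{3/2}$.
\end{proposition}

\begin{proof}
Let $Q<\infty$ be the best constant for the given $s$. We may also bound an operator by its Hilbert--Schmidt norm, using Proposition \ref{pr_vector} and \eqref{eq_Omega}. Together these give
\begin{equation}\label{eq_min}
\|\one_{V_r}P_s\one_{\Omega_\sigma}\|\ll\theta(r)\,r_\sigma^{3/2}\min\bigl(Q,e^{|\sigma|/2}\bigr).
\end{equation}

We work on $\ell^2(\Gamma)$. Let $a,b\ge0$ be unit vectors supported on $\{g\mid g^{-1}v_0\in V_r\}$ and $\{g\mid g^{-1}v_0\in V_\ell\}$. For a line $\LL$ with denominator $\le Ce^{2\ell}$, let $a_\LL$ and $b_\LL$ be the restrictions of $a$ and $b$ to $\{g\mid\LL\in\mathcal L(g)\}$. By Lemma \ref{le_Farey}(3),
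\begin{equation}\label{eq_overlap}
\sum_\LL\|a_\LL\|^2\ll\ell,\qquad\sum_\LL\|b_\LL\|^2\ll\ell .
\end{equation}

Consider a nonzero term $a(g)e^{-s|\gamma|}b(g\bar\gamma)$ of $\langle a,P_sb\rangle$. By Lemma \ref{le_Farey}(3) and (4), one of our lines $\LL$ belongs to $\mathcal L(g)\cap\mathcal L(g\bar\gamma)$ and meets $[g*,g\bar\gamma*]$. The segments $[g\bar p_{i-1}*,g\bar p_i*]$ cover $[g*,g\bar\gamma*]$, so one of them meets $\LL$. Cutting at both ends of the corresponding step gives
\[
\langle a,P_sb\rangle\ll\sum_{\sigma\in\E}e^{-\delta|\sigma|}\sum_{\LL=\LL_u}\ \sum_{y\in\Gamma:\ y^{-1}u\in\Omega_\sigma}(P_sa_\LL)(y)\,(P_sb_\LL)(y\bar\sigma).
\]
Use the projection $\Gamma\to V$, $y\mapsto y^{-1}u$. By Lemma \ref{le_Farey}(3), the functions $a_\LL$ and $b_\LL$ are supported over $V_{r+C}$ and $V_{\ell+C}$. The points $y$ and $y\bar\sigma$ lie over $\Omega_\sigma$ and $\Omega_{\sigma^{-1}}$. By \eqref{eq_min}, the innermost sum is
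\[
\ll\theta(r)\sqrt\ell\;r_\sigma^3\min\bigl(Q^2,e^{|\sigma|}\bigr)\|a_\LL\|\|b_\LL\| .
\]
Now $\min(Q^2,e^{|\sigma|})\le Q^{0.96}e^{0.52|\sigma|}$. Summing by means of \eqref{eq_overlap} and \eqref{eq_thin}, we get $Q\ll Q^{0.96}$. Hence $Q\ll1$.
\end{proof}

\begin{corollary}\label{cor_eta}
For $r\ge1$ we have $\|\one_{V_r}P_\delta\one_{V_r}\|\ll r^2$. Moreover,
\[
\|P_s\one_{v_0}\|^2\asymp\eta_s\asymp\eps^{-1/2}.
\]
\end{corollary}

\begin{proof}
The first assertion follows from Proposition \ref{pr_operator} by letting $s$ decrease to $\delta$. For $r=C\eps^{-1/2}$, Lemma \ref{le_loc} and Proposition \ref{pr_operator} give
\[
\eps^{-1}\ll\|\one_{V_r}P_s\one_{V_r}\|\ll\eta_s^{1/2}\eps^{-3/4}.
\]
Thus $\eta_s\gg\eps^{-1/2}$, and the reverse inequality is in Lemma \ref{le_square}. Finally, $\|P_s\one_{v_0}\|^2\ge\eta_s$ by positivity, and $\|P_s\one_{v_0}\|^2\ll\eta_s$ by Proposition \ref{pr_vector} with $r\to\infty$.
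\end{proof}

\subsection{Proof of Theorem \ref{th_closed}}
We claim that
\begin{equation}\label{eq_moment}
\sum_{\gamma\in G_0}(1+|\gamma|)e^{-s|\gamma|}\asymp\|P_s\one_{v_0}\|^2\asymp\eps^{-1/2}.
\end{equation}
The middle term is the sum of $e^{-s(|\gamma_1|+|\gamma_2|)}$ over the pairs with $\gamma_1\gamma_2\in G_0$. An element $\gamma$ is the concatenation of $\ll1+|\gamma|$ pairs, so the left side is $\gg\|P_s\one_{v_0}\|^2$. Conversely, $1+|\gamma|\ll\sum(1+|\sigma_i|)$, where the sum is over the steps of $\gamma$. So the left side is at most a constant times
\[
\sum_{\sigma\in\E}(1+|\sigma|)e^{-\delta|\sigma|}\sum_{u\in V}P_s(v_0,u)P_s(u\cdot\sigma,v_0)\ll\|P_s\one_{v_0}\|^2 .
\]
With Corollary \ref{cor_eta}, this proves \eqref{eq_moment}.

Let $f=\mathcal J\one_{v_0}\in L^2(G_0\backslash\mathcal Q)$, and put
\[
p(t)=e^{(1-z_0)t}\langle A_tf,f\rangle=e^{(2n-\delta)t}\sum_{\gamma\in G_0}m_t(\gamma).
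\]
Let $\nu$ be the part of the spectral measure of $f$ on which $\lambda=1-z^2$ with $z_0/2\le z\le z_0$. By \eqref{eq_sph}, up to an error $O(e^{-z_0t/2})$ the function $p$ is comparable to the nonincreasing function
\[
p_0(t)=\int e^{-(z_0-z)t}\,d\nu .
\]
By Lemma \ref{le_shadow} and \eqref{eq_moment}, for small $\eps$,
\[
\int_0^\infty(1+t)p_0(t)e^{-\eps t}\,dt\asymp\eps^{-1/2}.
\]
Taking $\eps=1/T$ gives $\int_0^T(1+t)p_0(t)\,dt\ll T^{1/2}$, so $p_0(T)\ll T^{-3/2}$. Splitting the integral at $T$ then gives $\eps^{-1/2}\ll T^{1/2}+p_0(T)\eps^{-2}$. Taking $\eps=a/T$ with a small constant $a$, we get $p_0(T)\gg T^{-3/2}$. Thus $p(t)\asymp t^{-3/2}$ for large $t$.

By Lemma \ref{le_shadow},
\[
\mathcal N_{G_0}(T-1)\ll\int_0^Te^{\delta t}p(t)\,dt\ll\mathcal N_{G_0}(T+2r).
\]
Hence $\mathcal N_{G_0}(T)\asymp e^{\delta T}T^{-3/2}$. In particular, a definite proportion of these elements lies in a single shell $t-1<|\gamma|\le t$ with $T-C\le t\le T$. The curves counted in Theorem \ref{th_closed} for $v=v_0$ form the orbit $G_0\alpha$. Lemma \ref{le_curves} completes the proof. \qed

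\section{Case of a class in $H_1(S_{1,n},\Z)$}\label{sec_main}

\subsection{Main result}
The \emph{weight} of a subset of $G$ is the sum of $e^{-\delta|\gamma|}$ over its elements. In this section we prove the following.

\begin{theorem}\label{th_upper}
Uniformly in $x\in H$ and $t\ge1$, the set
\[
\{\gamma\in G\mid x_0\cdot\gamma=x,\ t-1<|\gamma|\le t\}
\]
has weight $\ll\exp(-ct^{1/3})$.
\end{theorem}

\subsection{Geodesics below a given height}
We begin by producing many short detours that rise to a prescribed height and come back.

\begin{lemma}\label{le_detour}
For all $\ell\ge1$ and $v\in V$ there is a set $\mathcal D(v,\ell)$ of pairs $(a,a')\in G^2$ such that
\[
\bar a=\bar a',\qquad|a|,|a'|\ll\ell^4,\qquad\|v\cdot a\|\ge e^\ell\|v\|,
\]
and $\sum_{\mathcal D(v,\ell)}e^{-\delta(|a|+|a'|)}\gg1$.
\end{lemma}

\begin{proof}
Let $\eps=c\ell^{-2}$ with $c$ small. By Lemma \ref{le_square} and Corollary \ref{cor_eta}, the restriction of $\bar P_s$ to $\{\log\|g\|>\ell+1\}$ has $\ell^2$-norm at least $2$. By \eqref{eq_trunc}, the terms with $|\gamma|>\eps^{-2}$ contribute at most $1$ to this norm. So the pairs with $\bar a=\bar a'$, $\log\|\bar a\|>\ell+1$ and $|a|,|a'|\le\eps^{-2}$ have total weight at least $1$.

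For each such pair, one of the vectors $\bar a^{-1}v$ and $\bar a^{-1}\iota^{-1}v$ has norm at least $\|\bar a\|\|v\|/\sqrt2$. In the second case, multiply $a$ and $a'$ on the left by a fixed lift of $\iota$ to $G$.
\end{proof}

For $k\in\R$ and $\ell\ge1$, define a finite symmetric matrix $W_{k,\ell}$, indexed by the vectors $v\in V$ with $k-\ell\le\log\|v\|\le k$. Its entry $W_{k,\ell}(v,w)$ is the weight of the set of $\gamma$ such that $v\cdot\gamma=w$ and $\hgt(v,\cdot)\le k$ on $[o,\gamma o]$. The point of the next lemma is that the bound does not depend on $k$.

\begin{lemma}\label{le_ceiling}
We have $\|W_{k,\ell}\|\ll\ell^{12}$.
\end{lemma}

\begin{proof}
Let $C_0$ be the constant from Lemma \ref{le_glue}, and put $\ell'=\ell+2C_0+3$. Let $T\asymp\ell^4$, $T\ge1$, bound the lengths in the sets $\mathcal D(v,\ell')$. For $0<\eps\le1/T$, define $W$ as $W_{k,\ell}$ but with $s$ in place of $\delta$.

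A term of $W^N(v,v)$ is given by elements $\gamma_1,\dots,\gamma_N$ and the vectors $w_i=v\cdot\gamma_1\cdots\gamma_i$, where $w_N=v$. Choose $(a_i,a_i')\in\mathcal D(w_i,\ell')$ and form
\[
\gamma=\gamma_1\#a_1\#a_1'^{-1}\#\cdots\#\gamma_N\#a_N\#a_N'^{-1}.
\]
Then $v\cdot\gamma=v$. On the parts of $[o,\gamma o]$ corresponding to the $\gamma_i$ we have $\hgt(v,\cdot)\le k+C_0$. Each detour $a_i\#a_i'^{-1}$ has length $\ll T$ and reaches height $k+C_0+3$.

Suppose the part corresponding to $\gamma_i$ is known to start in $[m,m+1)$. Then the first time after $m$ at which the height equals $k+C_0+2$ belongs to the $i$-th detour. This leaves $\ll T^3$ possibilities for the integer parts of the next three division points. By \eqref{eq_decode}, each $\gamma$ arises at most $(CT^3)^N$ times. Since $\eps T\le1$, each set $\mathcal D(w_i,\ell')$ also has weight $\gg1$ with respect to $s$. Summing over all choices, we get
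\[
W^N(v,v)\le(CT^3)^NP_s(v,v).
\]
Letting $N\to\infty$ gives $\|W\|\le CT^3$. Now let $\eps\to0$.
\end{proof}

\subsection{Records}
For $\gamma\in G$ put $b_\gamma(u)=\hgt(v_0,X_u)$, in the notation of Construction \ref{con_sites}. This function is $1$-Lipschitz, and $b_\gamma(0)=0$.

\begin{definition}
Let $k$ be a positive integer. A site $u$ of $\gamma$ is a \emph{$B$-record of level $k$} if $b_\gamma<k$ on $[0,u]$ and $b_\gamma(u)\ge k-B$.
\end{definition}

A geodesic may gain height inside the thin part without making any records. We show that this rarely happens.

\begin{lemma}\label{le_records}
There is $B$ such that the following holds for all $v\in V$, $t\ge1$ and integers $M\ge1$. Consider the elements $\gamma$ with $|\gamma|\le t$, $v_0\cdot\gamma=v$ and $\max b_\gamma\ge M$ that have $B$-records of fewer than $M/B$ different levels. Their weight is $\ll te^{-M/4}$.
\end{lemma}

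\begin{proof}
For each $k=1,\dots,M$, the first time at which $b_\gamma=k$ lies in an interval $(u_{i-1},u_i]$ between consecutive sites. Let $\sigma_1,\dots,\sigma_j$ be the steps corresponding to these intervals, in order, each interval being counted once. Put $\ell_i=\lceil|\sigma_i|+2R\rceil$, which bounds the duration of the $i$-th of these steps. Let $k_i$ be the integer part of the maximum of $b_\gamma$ up to the end of that step. With $k_0=\ell_0=0$, we have
\[
1\le k_i-k_{i-1}\le\ell_i,\qquad\Sigma:=\ell_1+\dots+\ell_j\ge M .
\]
The initial site of $\sigma_i$ is an $\ell_i$-record of level $k_{i-1}+1$. If $\Sigma<Bj/2$, then $j>2M/B$ and at least half of the $\ell_i$ are at most $B$. This is excluded by hypothesis, so $\Sigma\ge\max(M,Bj/2)$.

Cut $\gamma$ as $\gamma_0\sigma_1\gamma_1\cdots\sigma_j\gamma_j$. For $0\le i<j$, on the segment corresponding to $\gamma_i$ we have $b_\gamma<k_i+1$. At both ends of this segment $b_\gamma\ge k_i-\ell_i-\ell_{i+1}$. By Theorem \ref{th_Rafi}, the element $\gamma_i$ is counted by the matrix $W_{k_i+C,\,\ell_i+\ell_{i+1}+2C}$. The last factor $\gamma_j$ is counted by $P_\delta^{\le t+R}$, and each $\sigma_i$ acts on $V$ as a permutation.

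For fixed $\sigma_i$ and $k_i$, the weight is thus at most $C^j$ times an entry of a product of these matrices. We bound this entry by the product of the norms, using Lemma \ref{le_ceiling} and \eqref{eq_trunc}. There are at most $\prod\ell_i$ choices of the $k_i$. So the elements with given $\sigma_1,\dots,\sigma_j$ have weight
\[
\ll t\prod_{i=1}^jC\ell_i^{25}e^{-\delta|\sigma_i|}\le te^{-M/4-Bj/8}\prod_{i=1}^jC\ell_i^{25}e^{\ell_i/2-\delta|\sigma_i|}.
\]
By \eqref{eq_thin}, the sum of each factor over $\sigma_i\in\E$ is at most a constant $C'$ independent of $B$. Choose $B$ with $C'e^{-B/8}\le1/2$ and sum over $j$.
\end{proof}

\subsection{Combinatorial problem}
The following lemma is the only step of the upper bound that uses the class $x$ rather than $\bar x$. Its proof is an insertion argument in the spirit of Kesten's pattern theorem \cite{Ke} and of growth tightness \cite{ACT}. Here the insertions are recovered from their effect on homology.

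\begin{lemma}\label{le_insert}
For every $B$ there are $C,c>0$ such that the following holds for all $x\in H$ and $t,m\ge1$. The elements $\gamma$ with $|\gamma|\le t$ and $x_0\cdot\gamma=x$ that have $B$-records of at least $m$ different levels have weight at most $Cte^{-cm}$.
\end{lemma}

\begin{proof}
Denote this weight by $\mathbf w$. We may assume that $m\le t+B$, since otherwise $\mathbf w=0$.

Let $p\in\Pi$ be the class of a loop around one puncture. It is nonzero because $n\ge2$. Pushing this puncture along two generators of the torus gives $\kappa^{(1)},\kappa^{(2)}\in K$ such that
\[
y\cdot\kappa^{(\nu)}=y+\bar y_\nu\,p\qquad(y\in H),
\]
where $\bar y_1,\bar y_2$ are the coordinates of $\bar y$. Fix a large constant $D$. Choose $a^{(1)},a^{(2)}\in G$ so that each $v\in V$ satisfies $\|v\cdot a^{(\nu)}\|\ge e^D\|v\|$ for at least one $\nu$. Then fix an integer $B'$ that is large in terms of $B$ and these elements.

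\emph{Insertion.} For each $\gamma$ under consideration, fix $J=\lceil m/B'\rceil$ of its $B$-records whose levels pairwise differ by at least $B'$. As $B'>B$, they occur in the order of their levels. Choose $N$ of them, with levels $k_1<\dots<k_N$, and cut there:
\[
\gamma=\gamma_0\gamma_1\cdots\gamma_N,\qquad v_i=v_0\cdot\gamma_0\cdots\gamma_{i-1},\qquad\|v_i\|\asymp e^{k_i}.
\]
Let $a_i$ be one of the $a^{(\nu)}$ with $\|v_i\cdot a_i\|\ge e^D\|v_i\|$. Let $w_i$ be a coordinate of $v_i$ of largest absolute value, and let $\kappa_i$ be the corresponding $\kappa^{(\nu)}$. Put
\[
\gamma'=\gamma_0\#a_1\#(a_1^{-1}\kappa_1)\#\gamma_1\#\cdots\#a_N\#(a_N^{-1}\kappa_N)\#\gamma_N .
\]
Then $|\gamma'|\le|\gamma|+CN$. Since $G$ fixes $p$,
\begin{equation}\label{eq_hom}
x_0\cdot\gamma'=x+(w_1+\dots+w_N)\,p .
\end{equation}

\emph{Recovery.} We show that a given $\gamma'$ arises from at most $C^N$ choices of $\gamma$ and of the $N$ records. We use two observations.

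First, $|w_i|\asymp e^{k_i}$ and $B'$ is large, so $|w_1+\dots+w_i|\asymp e^{k_i}$. Thus the sum $w_1+\dots+w_i$ leaves boundedly many possibilities for $k_i$.

Second, $\gamma'$ and $k_i$ locate the $i$-th insertion up to a bounded error. Indeed, there is a constant $C_3$, independent of $D$ and $B'$, such that $b_{\gamma'}\le k_i+C_3$ before the part corresponding to $a_i$. For the parts $\gamma_0,\dots,\gamma_{i-1}$ this follows from the definition of a record, Theorem \ref{th_Rafi} and Lemma \ref{le_glue}. For the earlier insertions it holds because $B'$ is large. At the end of the part corresponding to $a_i$ we have $b_{\gamma'}\ge k_i+D-C_3$. So if $D\ge2C_3+1$, the first time at which $b_{\gamma'}=k_i+C_3+1$ lies in the $i$-th insertion, which has bounded length.

Now proceed from the top. By \eqref{eq_hom}, $\gamma'$ determines $w_1+\dots+w_N$. Up to boundedly many choices, this gives $k_N$, then the position of the last insertion, and then the partial product preceding it. The latter determines $v_N$, and hence $w_N$ up to two choices. Subtract $w_N$ and repeat. After $N$ rounds all levels and all division points are known, up to $C^N$ choices. The claim follows from \eqref{eq_decode}.

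\emph{Counting.} Every $\gamma'$ satisfies $v_0\cdot\gamma'=\bar x$ and $|\gamma'|\ll t$. By \eqref{eq_trunc}, such elements have weight $\ll t$. Therefore
\[
\Bigl(\frac JN\Bigr)^N\mathbf w\le\binom JN\mathbf w\ll C^Nt .
\]
Take $N=\lfloor J/(eC)\rfloor$. If this number is zero, the bound $\mathbf w\ll t$ suffices.
\end{proof}

\subsection{Proof of Theorems \ref{th_upper} and \ref{th_main}}
Put $M=\lceil t^{1/3}\rceil$, and let $B$ be as in Lemma \ref{le_records}. Divide the set in Theorem \ref{th_upper} into three parts.
\begin{enumerate}
\item The sparse elements have weight $\ll e^{-t/2}$, by \eqref{eq_thin}.
\item If $\gamma$ is not sparse and $\max b_\gamma<M$, then all the vectors $v_0\cdot p_i$ lie in $V_{M+R}$. By Corollary \ref{cor_eta}, Lemma \ref{le_cut} applies with $s=\delta$ and $Z=CM^2$. These elements have weight $\ll M^2e^{-ct/M^2}$.
\item The elements with $\max b_\gamma\ge M$ have weight $\ll te^{-M/4}+te^{-cM/B}$, by Lemmas \ref{le_records} and \ref{le_insert}.
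\end{enumerate}
Each of these bounds is $\ll\exp(-c't^{1/3})$. This proves Theorem \ref{th_upper}.

By Lemma \ref{le_curves}(1), every geodesic counted by $h_{1,n}(L,x)$ has the form $\gamma^{-1}\alpha$ with $x_0\cdot\gamma=x$ and $|\gamma|\le\log L+C$. Summing Theorem \ref{th_upper} over integers $t$, we get, uniformly in $x$,
\[
h_{1,n}(L,x)\ll\sum_{0\le t\le\log L+C}e^{\delta t-ct^{1/3}}\ll L^\delta e^{-c(\log L)^{1/3}} .
\]
The lower bound was proved in Section \ref{sec_gen}. The constants in Theorems \ref{th_lower} and \ref{th_upper} do not involve the hyperbolic metric or the class $x$. Hence $C_1$ and $C_2$ depend only on $n$, and Theorem \ref{th_main} is proved. \qed

\begin{thebibliography}{99}
\bibitem{Al} G. Alexopoulos, \emph{A lower estimate for central probabilities on polycyclic groups}, Canad. J. Math. 44 (1992).
\bibitem{ACT} G. Arzhantseva, C. Cashen, J. Tao, \emph{Growth tight actions}, Pacific J. Math. 278 (2015).
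\bibitem{ABEM} J. Athreya, A. Bufetov, A. Eskin, M. Mirzakhani, \emph{Lattice point asymptotics and volume growth on Teichm\"uller space}, Duke Math. J. 161 (2012).
\bibitem{AG} A. Avila, S. Gou\"ezel, \emph{Small eigenvalues of the Laplacian for algebraic measures in moduli space, and mixing properties of the Teichm\"uller flow}, Ann. of Math. 178 (2013).
\bibitem{AR} A. Avila, M. J. Resende, \emph{Exponential mixing for the Teichm\"uller flow in the space of quadratic differentials}, Comment. Math. Helv. 87 (2012).
\bibitem{BBF} M. Bestvina, K. Bromberg, K. Fujiwara, \emph{Constructing group actions on quasi-trees and applications to mapping class groups}, Publ. Math. IH\'ES 122 (2015).
\bibitem{Bus} P. Buser, \emph{Geometry and spectra of compact Riemann surfaces}, Birkh\"auser, 1992.
\bibitem{CMS} D. Chen, M. M\"oller, A. Sauvaget, \emph{Masur--Veech volumes and intersection theory: the principal strata of quadratic differentials}, Duke Math. J. 172 (2023); arXiv:1912.02267.
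\bibitem{Cou} R. Coulon, \emph{Patterson--Sullivan theory for groups with a strongly contracting element}, Ergodic Theory Dynam. Systems 44 (2024); arXiv:2206.07361.
\bibitem{EKZ} A. Eskin, M. Kontsevich, A. Zorich, \emph{Sum of Lyapunov exponents of the Hodge bundle with respect to the Teichm\"uller geodesic flow}, Publ. Math. IH\'ES 120 (2014).
\bibitem{EMR} A. Eskin, M. Mirzakhani, K. Rafi, \emph{Counting closed geodesics in strata}, Invent. Math. 215 (2019); arXiv:1206.5574.
\bibitem{GM} F. Gardiner, H. Masur, \emph{Extremal length geometry of Teichm\"uller space}, Complex Variables Theory Appl. 16 (1991).
\bibitem{GeMa} I. Gekhtman, B. Ma, \emph{Dynamics of subgroups of mapping class groups}, arXiv:2311.03779.
\bibitem{Go} S. Gou\"ezel, \emph{Local limit theorem for symmetric random walks in Gromov-hyperbolic groups}, J. Amer. Math. Soc. 27 (2014).
\bibitem{GL} S. Gou\"ezel, S. Lalley, \emph{Random walks on co-compact Fuchsian groups}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013).
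\bibitem{Ha} U. Haagerup, \emph{An example of a non nuclear $C^*$-algebra, which has the metric approximation property}, Invent. Math. 50 (1979).
\bibitem{Ke} H. Kesten, \emph{On the number of self-avoiding walks}, J. Math. Phys. 4 (1963).
\bibitem{LR} A. Lenzhen, K. Rafi, \emph{Length of a curve is quasi-convex along a Teichm\"uller geodesic}, J. Differential Geom. 88 (2011).
\bibitem{Min} Y. Minsky, \emph{Quasi-projections in Teichm\"uller space}, J. Reine Angew. Math. 473 (1996).
\bibitem{Mirz} M. Mirzakhani, \emph{Growth of the number of simple closed geodesics on hyperbolic surfaces}, Ann. of Math. 168 (2008).
\bibitem{Pat} I. M. Patsankov, \emph{Lengths of simple closed geodesics on hyperbolic surfaces in prescribed homology classes}, arXiv:2606.24836.
\bibitem{PS} R. Phillips, P. Sarnak, \emph{Geodesics in homology classes}, Duke Math. J. 55 (1987).
\bibitem{Rafi} K. Rafi, \emph{Hyperbolicity in Teichm\"uller space}, Geom. Topol. 18 (2014); arXiv:1011.6004.
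\bibitem{Sul} D. Sullivan, \emph{Related aspects of positivity in Riemannian geometry}, J. Differential Geom. 25 (1987).
\bibitem{Var} N. Th. Varopoulos, \emph{Analysis on Lie groups}, Rev. Mat. Iberoam. 12 (1996).
\bibitem{Yang} W. Yang, \emph{Statistically convex-cocompact actions of groups with contracting elements}, Int. Math. Res. Not. (2019).
\end{thebibliography}

\end{document}
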